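\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{oss}[teo]{Remark}

\newcommand{\re}{\mathbb{R}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\av}[1]{\bigl\langle #1\bigr\rangle}
\numberwithin{equation}{section}

\begin{document}

\title[1-D symmetry for arbitrary nonlinearities]
{One-dimensional symmetry for fractional diffusion equations
with an arbitrary nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider bounded solutions of $(-\Delta)^su=f(u)$ in $\re^n$, for
$0<s<1/2$, with no structural assumption on $f$. We prove that if
minimizing nonlocal minimal cones in $\re^n$ are flat, then for every
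$f$ global minimizers in $\re^n$, and monotone solutions with constant
limits in $\re^{n+1}$, depend on one variable. For $s$ close to $1/2$,
independently of $f$, this gives the fractional conjecture of De Giorgi
with constant limits up to dimension $8$, for all nonlinearities. In
dimension $4$ we obtain it for every $s<1/2$.

For $3/10<s<1/2$ and every $f$, we also show that all bounded stable
solutions in $\re^3$ and all bounded monotone solutions in $\re^4$ are
one-dimensional. The first statement is the fractional analogue of a
conjecture of Dancer in dimension three.
\end{abstract}

\maketitle

\section{Introduction and results}

This paper concerns the one-dimensional (or 1-D) symmetry of bounded
solutions of
\begin{equation}\label{eq}
(-\Delta)^su=f(u)\quad\text{in }\re^n,\qquad 0<s<1/2.
\end{equation}
Throughout, $n\geq2$ and $f$ is any $C^{1,\alpha}$ function with
$\alpha>1-2s$. We call $u$ 1-D if $u(x)=g(e\cdot x)$ for some unit
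vector $e$.

De Giorgi conjectured that bounded monotone solutions of
$-\Delta u=u-u^3$ are 1-D for $n\leq8$. This was proved for $n=2,3$ in
\cite{GG,AC}, and by Savin \cite{S1} for $n\leq 8$ when $u$ tends to
$\pm1$ along the direction of monotonicity. The limit assumption has
recently been removed through the classification of stable solutions;
see \cite{CFFFS,LLWWWW} for $n=4$ and the preprint \cite{OA} for
$n\leq8$. These last works treat the Allen--Cahn nonlinearity. For
$n\leq3$, instead, the symmetry of monotone solutions holds for every
$f$ \cite{AAC}, and Dancer \cite{D} conjectured that in low dimensions
bounded stable solutions are 1-D for general $f$.

For the fractional Laplacian, the results known to us that hold for all
nonlinearities are the following. Stable solutions are 1-D if $n=2$
\cite{CS2,SV}, and if $n=3$ and $s=1/2$ (Figalli and Serra \cite{FS}).
Global minimizers and monotone solutions are 1-D if $n=3$ and
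$1/2\leq s<1$, by the energy estimates of Cabr\'e and Cinti
\cite{CC1,CC}. The paper \cite{CC} left open the case $n=3$, $s<1/2$,
and all dimensions $n\geq4$.

Later progress on these cases has concerned double-well potentials.
Savin \cite{S2} treated $s\geq1/2$. For $s<1/2$, Dipierro, Serra, and
Valdinoci \cite{DSV} proved an improvement of flatness for level sets.
It reduces the problem for minimizers to the flatness of the nonlocal
minimal cones of Caffarelli, Roquejoffre, and Savin \cite{CRS}. Monotone
solutions in $\re^3$ were treated in \cite{DFV}, and stable solutions in
\cite{CCS2}. These proofs rely on the two wells, on their
nondegeneracy, and on the 1-D solution joining them. For a general $f$
the potential may have infinitely many wells, of different depths, or
none at all, and there may be no 1-D solution to compare with.

We show that for $s<1/2$ none of this structure is needed. Set
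$K(x)=|x|^{-n-2s}$, so that
$(-\Delta)^su(x)=c_{n,s}\int(u(x)-u(z))K(x-z)\,dz$. Let $G'=-f$ and
$$
\mathcal E(u,B)=\frac{c_{n,s}}4\iint_{\re^{2n}\setminus(B^c\times B^c)}
|u(x)-u(z)|^2K(x-z)\,dx\,dz+\int_BG(u)\,dx .
$$

\begin{defin}
Let $u$ be a bounded solution of \eqref{eq}.
\begin{enumerate}
\item[a)] $u$ is a \emph{global minimizer} if
$\mathcal E(u,B)\leq\mathcal E(w,B)$ for every ball $B$ and every
bounded $w$ with $w=u$ outside $B$.
\item[b)] $u$ is \emph{stable} if, for every Lipschitz $\xi$ with compact
support,
$$
\int f'(u)\xi^2\,dx\leq\frac{c_{n,s}}2\iint|\xi(x)-\xi(z)|^2K(x-z)\,dx\,dz .
$$
\item[c)] $u$ is \emph{monotone} if $\partial_{x_n}u>0$. It has
\emph{constant limits} if, in addition, the profiles
$\underline u(x')=\lim_{x_n\to-\infty}u$ and
$\overline u(x')=\lim_{x_n\to+\infty}u$ are constant.
\end{enumerate}
\end{defin}

Global minimizers and monotone solutions are stable. By a
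\emph{minimizing cone} we mean a cone $E\subset\re^n$, with $E$ and
$E^c$ of positive measure, which locally minimizes the nonlocal
perimeter with kernel $K$ in the sense of \cite{CRS}. Our first result
reduces the symmetry problem to these cones, in every dimension and for
every $f$.

\begin{teo}\label{main}
Let $0<s<1/2$, and assume that every minimizing cone in $\re^n$ is a
half-space. Then, for every $f$, the bounded global minimizers of
\eqref{eq} in $\re^n$ and the bounded monotone solutions with constant
limits in $\re^{n+1}$ are 1-D.

In particular, there is $s_*<1/2$, independent of $f$, such that for
$s_*<s<1/2$ bounded global minimizers are 1-D up to dimension $7$, and
bounded monotone solutions with constant limits are 1-D up to
dimension $8$.
\end{teo}

The last assertion uses the theorem of Caffarelli and Valdinoci
\cite{CV} that minimizing cones are flat for $n\leq7$ and $s$ close to
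$1/2$. The hypothesis on cones fails for $n=8$ and $s$ close to $1/2$
\cite{NP}. In $\re^3$, cones have been classified for $s$ close to
$1/2$ \cite{CV,CCS1} and for $s$ close to $0$ \cite{T}; see \cite{DSTV}
for stable cones in higher dimensions. In the next two theorems we use
a direct argument instead.

\begin{teo}\label{low}
Let $0<s<1/2$ and let $f$ be arbitrary. Then bounded global minimizers
and bounded monotone solutions in $\re^3$ are 1-D. So are bounded
monotone solutions with constant limits in $\re^4$.
\end{teo}

\begin{teo}\label{stable}
Let $3/10<s<1/2$ and let $f$ be arbitrary. Then every bounded stable
solution in $\re^3$, and every bounded monotone solution in $\re^4$,
is 1-D.
\end{teo}

\begin{oss}
We do not obtain Theorem \ref{stable} for all $f$ when $s\leq3/10$. In
that range we prove it if every zero $t$ of $f$ in $[\inf u,\sup u]$
with $f'(t)\leq0$ minimizes $G$ on this interval; see Lemma
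\ref{levels} and Proposition \ref{last}. We also do not classify
minimizing cones in dimensions $4$, $5$, and $6$, and our proofs do not
apply to $s\geq1/2$.
\end{oss}

A \emph{blow-down} of $u$ is an $L^1_{\rm loc}$ limit of $u(R_kx)$ with
$R_k\to\infty$. We call a function \emph{flat} if it equals
$p+(q-p)\chi_{\{e\cdot x>0\}}$ with $p<q$ and $|e|=1$. The three
theorems rest on the following Liouville theorem.

\begin{teo}\label{flat}
Let $0<s<1/2$, let $f$ be arbitrary, and let $u$ be a bounded stable
solution in $\re^n$. If every blow-down of $u$ is flat, then
$u(x)=g(e\cdot x)$ with $g'>0$.
\end{teo}

We use no barriers to prove it. We insert $(|\nabla u|-b\cdot\nabla u)\eta$
in the stability inequality, where $|b|\leq1$. Together with the
linearized equation, this gives relations for the measure $|\nabla u|\,dx$
and the vector $\nabla u/|\nabla u|$ in which $f$ does not appear. The
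case $b=0$ is the nonlocal form of the Sternberg--Zumbrun inequality
\cite{SZ}. We then linearize the tilt of $\nabla u$, as in the
regularity theory of De Giorgi and Allard and in Wang's proof
\cite{W} of Savin's theorem.

It remains to show that blow-downs are flat. They are nonconstant and
homogeneous in the situations that we consider, but a priori they may
take infinitely many values. In $\re^3$ we classify them with the same
test function. For minimizers in any dimension, we show that they take
only two values.

The paper is organized as follows:
\begin{itemize}
\item Section 2 contains the consequences of stability and the energy
estimate.
\item In section 3 we prove that blow-downs are homogeneous.
\item In section 4 we prove Theorem \ref{flat}.
\item In section 5 we classify homogeneous blow-downs in $\re^3$, and
monotone ones in $\re^4$.
\item In section 6 we show that blow-downs of minimizers have two phases.
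\item In section 7 we prove Theorems \ref{main}, \ref{low}, and
\ref{stable}.
\end{itemize}

\section{Energy estimate for stable solutions}

From now on $u$ is a bounded stable solution of \eqref{eq}. By
\cite[Lemma 4.4]{CS1}, $u\in C^2$ and $\nabla u$, $D^2u$ are bounded.
Constants may depend on $n$, $s$, and $u$. Set
$$
d\mu=|\nabla u|\,dx,\qquad \nu=\frac{\nabla u}{|\nabla u|},\qquad
\av{h}=\iint h(x,z)K(x-z)\,d\mu(x)\,d\mu(z).
$$
Inside a double integral we write $\eta=\eta(x)$, $\bar\eta=\eta(z)$,
$[\eta]=\eta-\bar\eta$, and
$$
\kappa=1-\nu\cdot\bar\nu=\tfrac12|\nu-\bar\nu|^2 .
$$
The same notation is used for a $BV_{\rm loc}$ function $w$, with
$\mu=|Dw|$ and $Dw=\nu\mu$.

\begin{lem}\label{ident}
Let $\eta$ be Lipschitz with compact support, let $b,e\in\re^n$ with
$|b|\leq1$, and set $\varphi=1-b\cdot\nu\geq0$. Then
\begin{gather}
\av{\eta^2\varphi\kappa}\leq\tfrac12\av{\varphi\bar\varphi[\eta]^2},\label{A}\\
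\av{\eta\,(e\cdot\nu)\kappa}=\tfrac12\av{[\eta][e\cdot\nu]},\label{B}\\
\av{[\eta](\nu_i\bar\nu_j-\nu_j\bar\nu_i)}=0\quad\text{for all }i,j.\label{C}
\end{gather}
\end{lem}

\begin{proof}
Differentiating \eqref{eq} gives
\begin{equation}\label{lin}
c_{n,s}\int(\nabla u(x)-\nabla u(z))K(x-z)\,dz=f'(u)\nabla u(x).
\end{equation}
The integrals below converge absolutely, because $2s<1$, $\nabla u$ is
bounded and Lipschitz, and
$|\nabla u(z)||\nu-\bar\nu|\leq2|\nabla u(x)-\nabla u(z)|$.

Let $g=|\nabla u|-b\cdot\nabla u$. Where $\nabla u\neq0$, the scalar
product of \eqref{lin} with $\nu(x)-b$ gives
$$
(-\Delta)^sg-f'(u)g=-c_{n,s}\int\kappa K\,d\mu(z).
$$
Elsewhere $g=0$. Use stability with $\xi=g\eta$, and the identity
$[g\eta]^2=[g][g\eta^2]+g\bar g[\eta]^2$. This gives \eqref{A}.

The component of \eqref{lin} orthogonal to $\nu(x)$ says that
$\int(\bar\nu-(\nu\cdot\bar\nu)\nu)K\,d\mu(z)=0$. Hence
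$$
\nu\int\kappa K\,d\mu(z)=\int[\nu]K\,d\mu(z),\qquad
\int(\nu_i\bar\nu_j-\nu_j\bar\nu_i)K\,d\mu(z)=0.
$$
Integrating against $\eta\,d\mu(x)$ and exchanging $x$ and $z$, we get
\eqref{B} and \eqref{C}.
\end{proof}

The next $BV$ estimate is due to Cabr\'e, Cinti, and Serra \cite{CCS2},
following \cite{CSV}. We include a short proof.

\begin{lem}\label{BV}
For every ball $B_R=B_R(x_0)$,
\begin{equation}\label{morrey}
\mu(B_R)\leq CR^{n-1},\qquad \av{\chi_{B_R\times B_R}\kappa}\leq CR^{n-2-2s}.
\end{equation}
\end{lem}

\begin{proof}
Let $m(R)=\sup_{x_0}R^{1-n}\mu(B_R(x_0))<\infty$. Let $\eta\geq0$ be a
standard cutoff equal to $1$ in $B_R$ and supported in $B_{2R}$. With
$b=0$, \eqref{A} can be written as
$$
\av{\eta\bar\eta\kappa}\leq\tfrac12\av{[\eta]^2\nu\cdot\bar\nu}
=\tfrac12\int\nabla u(x)\cdot\int[\eta]^2K\,\nabla u(z)\,dz\,dx .
$$
Since $2s<1$, we have
$\|\nabla_z([\eta]^2K)\|_{L^1(dz)}\leq CR^{-1-2s}(1+|x-x_0|/R)^{-n-2s}$.
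Integrate by parts in $z$, and cover $\re^n$ by balls of radius $R$. We
find $\av{\eta\bar\eta\kappa}\leq CR^{n-2-2s}m(R)$. On the other hand,
$$
\av{\eta\bar\eta\kappa}\geq(2R)^{-n-2s}
\Bigl(\mu(B_R)^2-\Bigl|\int_{B_R}\nabla u\Bigr|^2\Bigr),\qquad
\Bigl|\int_{B_R}\nabla u\Bigr|\leq CR^{n-1}.
$$
Thus $m(R)^2\leq C(1+m(R))$, and both bounds follow.
\end{proof}

By \eqref{morrey}, for all $x$ and all $\delta>0$,
\begin{equation}\label{diag}
\int_{B_\delta(x)}|x-z|^2K\,d\mu(z)\leq C\delta^{1-2s},\qquad
\int_{B_\delta(x)^c}K\,d\mu(z)\leq C\delta^{-1-2s}.
\end{equation}
Relations \eqref{A}--\eqref{C}, \eqref{morrey}, and \eqref{diag} hold,
with the same constants, for all rescalings $u(x_0+R\,\cdot)$.

Let $v(x,\la)$ be the extension of $u$ to $\re^{n+1}_+$ of Caffarelli
and Silvestre \cite{CaS}. Thus ${\rm div}(\la^{1-2s}\nabla v)=0$, and
$-d_s\la^{1-2s}v_\la=f(u)$ on $\{\la=0\}$, where $d_s>0$. We write
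$X=(x,\la)$, and $B_R^+$ for a half-ball in $\re^{n+1}_+$ centered on
$\{\la=0\}$.

\begin{lem}\label{compact}
\begin{enumerate}
\item[a)] $\int_{B_R^+}\la^{1-2s}|\nabla v|^2\leq CR^{n-2s}$ for every
half-ball.
\item[b)] Let $w_k$ be uniformly bounded functions satisfying uniformly
the first bound in \eqref{morrey}. Then a subsequence converges in
$L^1_{\rm loc}$, and the gradients of the extensions converge in
$L^2(B_r^+,\la^{1-2s})$ for every $r$.
\item[c)] Let $w$ be a blow-down of $u$. Then $w$ satisfies \eqref{A}
and \eqref{morrey}, and $|\nabla u_k|\,dx\rightharpoonup|Dw|$ along the
corresponding sequence $u_k$. If $u$ is monotone, then $w$ also
satisfies $\nu_n\geq0$ and
$\av{\eta\,\nu_n\kappa}\leq\frac12\av{[\eta][\nu_n]}$ for $\eta\geq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $h\in L^\infty\cap BV_{\rm loc}$, let $H$ be its extension, and let
$\zeta$ be a cutoff equal to $1$ in $B_{2r}$. The extension of $\zeta h$
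has energy $C[\zeta h]^2_{H^s}$. In $B_r^+$, the gradient of the
extension of $(1-\zeta)h$ is estimated directly from the Poisson kernel.
Interpolating $W^{2s,1}$ between $L^1$ and $BV$, we obtain
\begin{align*}
\int_{B_r^+}\la^{1-2s}|\nabla H|^2
&\leq C\|h\|_\infty\|\zeta h\|_{1}^{1-2s}\,|D(\zeta h)|(\re^n)^{2s}\\
&\quad+C_r\Bigl(\int\frac{|h|\,dz}{(1+|z|)^{n+2s}}\Bigr)^2 .
\end{align*}
Applied to the rescalings of $u$, this gives a). Applied to
$w_k-\lim w_k$, it gives b).

For c), let $\mu_k=|\nabla u_k|\,dx$, and divide a bounded region into
cubes $Q$ of side $\delta$. By \eqref{morrey},
$$
\sum_Q\bigl(\mu_k(Q)-|Du_k(Q)|\bigr)^2\leq
\sum_Q\bigl(\mu_k(Q)^2-|Du_k(Q)|^2\bigr)\leq C\delta^{n+2s}.
$$
Hence $\sum_Q(\mu_k(Q)-|Du_k(Q)|)\leq C\delta^s$. Let $k\to\infty$, on a
grid whose faces are null for the weak limit of $\mu_k$, and then let
$\delta\to0$. It follows that this limit is $|Dw|$.

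By Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP}, the double
integrals converge when restricted to bounded regions away from the
diagonal. Those with nonnegative integrand are therefore lower
semicontinuous. The right-hand sides of \eqref{A} and \eqref{B}
converge, since by \eqref{diag} their tails and their parts near the
diagonal are uniformly small. For \eqref{B} we also use the
Cauchy--Schwarz inequality and the second bound in \eqref{morrey}.
\end{proof}

\section{Monotonicity formula and homogeneity of blow-downs}

For balls with a fixed center, set
$$
D(R)=\frac{d_s}2\int_{B_R^+}\la^{1-2s}|\nabla v|^2,\quad
N(R)=d_s\int_{\partial B_R^+\cap\{\la>0\}}\la^{1-2s}(\partial_rv)^2,
$$
and $P(R)=\int_{B_R}G(u)$. The Pohozaev identity \cite[Lemma 3.1]{CC}
reads
\begin{equation}\label{poh}
(n-2s)D+nP=RD'-RN+RP'.
\end{equation}
It yields a sharp estimate for the potential energy, once the right
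constant is subtracted from $G$.

\begin{lem}\label{pressure}
There is $\ell_u\in\re$ such that, for every ball,
\begin{equation}\label{ell}
\Bigl|\int_{B_R(x_0)}(G(u)-\ell_u)\,dx\Bigr|\leq CR^{n-2s}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{poh}, $(R^{-n}P)'=R^{-n-1}((n-2s)D-RD'+RN)$. Since
$0\leq N\leq2D'$, Lemma \ref{compact} a) shows that $R^{-n}P$ varies by
at most $CR^{-2s}$ on $[R,2R]$. Hence the mean of $G(u)$ on $B_R(x_0)$
converges at this rate as $R\to\infty$. The limit does not depend on
$x_0$, because $G(u)$ is bounded.
\end{proof}

Let $c_u$ be the minimum of $G$ on $[\inf u,\sup u]$, so that
$c_u\leq\ell_u$.

We shall use that a monotone solution satisfies
$\mathcal E(u,B)\leq\mathcal E(w,B)$ whenever $w=u$ outside $B$ and
$\underline u\leq w\leq\overline u$. This is \cite[Proposition 6.2]{CC}.
It is stated there for the extensions, and one passes to $\mathcal E$ by
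cutting off the extension of $w-u$ at infinity, as in
\cite[Lemma 7.2]{CRS}.

\begin{lem}\label{levels}
We have $\ell_u=c_u$ in each of the following cases:
\begin{enumerate}
\item[a)] $u$ is a global minimizer;
\item[b)] $u$ is monotone, and each of $\underline u$, $\overline u$ is
constant or of the form $g(e\cdot x')$ with $g'>0$;
\item[c)] $G(t)=c_u$ for every $t\in[\inf u,\sup u]$ with $f(t)=0$ and
$f'(t)\leq0$.
\end{enumerate}
\end{lem}

\begin{proof}
a) Replace $u$ by a constant $\tau$ in $B_R$. Since $2s<1$, minimality
gives $P(R)\leq G(\tau)|B_R|+CR^{n-2s}$. Thus $\ell_u\leq G(\tau)$.

b) Let $m=\inf\underline u$, $\widetilde m=\sup\underline u$,
$\widetilde M=\inf\overline u$, and $M=\sup\overline u$. Each of these
constants is a locally uniform limit of translates of $u$. By
\eqref{ell}, $G=\ell_u$ at all four. If a bounded increasing solution
exists in $\re$, then $G$ is larger between its limits than at the
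limits \cite[Theorem 2.2]{CS1}. Hence $G\geq\ell_u$ on
$[m,\widetilde m]\cup[\widetilde M,M]$. Any other $\tau\in[m,M]$
satisfies $\underline u<\tau<\overline u$, and the comparison in a)
applies.

c) Let $u_k\to w$ be a blow-down. Then
$f(u_k)=R_k^{-2s}(-\Delta)^su_k\to0$ in distributions, and
$\int f'(u_k)\xi^2\leq C_\xi R_k^{-2s}$. So $f(w)=0$ and $f'(w)\leq0$
a.e. By \eqref{ell}, $\ell_u$ is the mean of $G(w)$ on $B_1$.
\end{proof}

Homogeneous will always mean homogeneous of degree zero.

\begin{prop}\label{homog}
Let $u$ be nonconstant, and assume that $\ell_u=c_u$ or that $n<10s$.
Then, for every center,
\begin{equation}\label{radial}
\int_0^\infty r^{2s-n}N(r)\,dr\leq C,
\end{equation}
and every blow-down of $u$ is homogeneous and nonconstant.
\end{prop}

\begin{proof}
Once \eqref{radial} is proved, Lemma \ref{compact} b) shows that the
extension of any blow-down has zero radial derivative. Hence the
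blow-down is homogeneous. The same lemma shows that
\begin{equation}\label{zero}
R_k^{2s-n}D(2R_k)\to0\quad\text{if }u(R_k\,\cdot)\text{ converges to a constant.}
\end{equation}

\textbf{Case 1}: $\ell_u=c_u$. Normalize $c_u=0$. Then $P$ is nonnegative
and nondecreasing, and $\Phi=R^{2s-n}(D+P)$ is bounded. By \eqref{poh},
as in \cite[Proposition 3.2]{CC},
$$
\Phi'=R^{2s-n}N+2sR^{2s-n-1}P\geq0.
$$
This gives \eqref{radial}. It also gives
$\int^\infty R^{2s-n-1}P\,dR<\infty$, and so $R^{2s-n}P(R)\to0$. If a
blow-down were constant, then $\Phi(R_k)\to0$ by \eqref{zero}. Thus
$\Phi\equiv0$ and $u$ would be constant.

\textbf{Case 2}: $n<10s$. We use the radial derivative as a test
function. This idea comes from \cite{CFRS} for $s=1$ and from \cite{CSP}
for $s=1/2$; the range $n<10s$ already appears in \cite{RS}. Take the
center to be $0$, and let $Z=X\cdot\nabla v$. By the Poisson formula,
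$\nabla_xv$, $D_x^2v$, $\la^{1-2s}v_\la$, and $\la^{1-2s}\nabla_xv_\la$
are bounded. Using the equation for $v_{\la\la}$, we find
$|\nabla Z|\leq C\la^{2s-1}$ on bounded sets, and
$$
{\rm div}(\la^{1-2s}\nabla Z)=0,\qquad
-d_s\la^{1-2s}Z_\la=f'(u)Z+2sf(u)\ \text{ on }\{\la=0\}.
$$
Stability implies
$\int f'(u)\xi(x,0)^2\leq d_s\int\la^{1-2s}|\nabla\xi|^2$ for compactly
supported $\xi$ of finite energy in $\re^{n+1}_+$. Take $\xi=Z\eta$, and
use the weak equations for $Z$ and for $v$ with test function $Z\eta^2$:
$$
0\leq\int\la^{1-2s}\bigl\{Z^2|\nabla\eta|^2+2s\nabla v\cdot\nabla(Z\eta^2)\bigr\}.
$$
Since $\nabla v\cdot\nabla Z=|\nabla v|^2+\frac12X\cdot\nabla|\nabla v|^2$,
an integration by parts turns this into
$$
0\leq\int\la^{1-2s}\bigl\{Z^2|\nabla\eta|^2+2sZ\nabla v\cdot\nabla\eta^2
-s\bigl((n-2s)\eta^2+X\cdot\nabla\eta^2\bigr)|\nabla v|^2\bigr\}.
$$
Choose $\eta^2=\max(|X|,\ep)^{2s-n}$ in $B_R^+$, cut off in
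$B_{2R}^+\setminus B_R^+$. The last term is nonpositive in $B_\ep^+$ and
vanishes in $B_R^+\setminus B_\ep^+$. Letting $\ep\to0$,
$$
\frac{(n-2s)(10s-n)}4\int_0^Rr^{2s-n}N(r)\,dr\leq CR^{2s-n}D(2R).
$$
This gives \eqref{radial}. If a blow-down were constant, then
$N\equiv0$ by \eqref{zero}, and so $v\equiv v(0)$.
\end{proof}

\section{Solutions with flat blow-downs}

\begin{proof}[Proof of Theorem \ref{flat}]
Define the excess
$$
\ep(R)=R^{1-n}\min_{|e|=1}\int_{B_R}(1-e\cdot\nu)\,d\mu
=R^{1-n}\Bigl(\mu(B_R)-\Bigl|\int_{B_R}\nabla u\Bigr|\Bigr).
$$
By the hypothesis and Lemma \ref{compact} c), $\ep(R)\to0$ as
$R\to\infty$, and $\mu(B_R)\geq cR^{n-1}$ for large $R$, with $c>0$.
If $\ep(R)=0$ for arbitrarily large $R$, then $\nu$ is constant. Hence
$u=g(e\cdot x)$ with $g'\geq0$, and $g'>0$ by \eqref{lin}.

Otherwise, let $R_k$ maximize $\ep$ on $[k,\infty)$, and set
$\ep_k=\ep(R_k)>0$. Rescale by $R_k$, and rotate so that the optimal
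vector in $B_1$ is $e_n$. Let $\mu_k$ and $\nu_k$ correspond to the
rescaled solution. We use them in $\av{\cdot}$, with
$\varphi=1-e_n\cdot\nu_k$. Along a subsequence,
$$
\mu_k\rightharpoonup\mu_\infty=\theta\,\mathcal H^{n-1}|_\Pi,\qquad
\Pi=\{x_n=0\},\quad\theta>0.
$$
Set
$$
g_k=\frac{\nu_k-e_n}{\sqrt{\ep_k}},\qquad
\omega_k=\frac{\varphi\,\mu_k}{\ep_k}=\tfrac12|g_k|^2\mu_k .
$$
Then $\omega_k(B_1)=1$, and $\int_{B_1}g_{k,i}\,d\mu_k=0$ for $i<n$. We
shall prove that $\omega_k(B_1)\to0$, which is a contradiction.

\textbf{Step 1: a Caccioppoli inequality.} For $r\geq1$, the rescaled
excess in $B_r$ is at most $\ep_k$, and $\mu_k(B_r)\geq cr^{n-1}$.
Hence the optimal vectors in $B_r$ and $B_{2r}$ differ by at most
$C\sqrt{\ep_k}$. Therefore
\begin{equation}\label{growth}
\omega_k(B_r)\leq Cr^{n-1}(1+\log r)^2\quad\text{for }r\geq1.
\end{equation}
Add \eqref{A}, with $b=e_n$, to \eqref{B}, with $e=e_n$ and with
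$\eta^2$ in place of $\eta$. For $\eta\geq0$ we get
\begin{equation}\label{sum}
\av{\eta^2\kappa}\leq\tfrac12\av{\varphi\bar\varphi[\eta]^2}
-\tfrac12\av{[\eta^2][\varphi]}.
\end{equation}
Since $\varphi=\frac12|\nu_k-e_n|^2$, we have
\begin{equation}\label{dphi}
|[\varphi]|\leq\sqrt\kappa\,(\sqrt\varphi+\sqrt{\bar\varphi}).
\end{equation}
By \eqref{dphi}, the bound $\varphi\leq2$, and the Cauchy--Schwarz
inequality, \eqref{sum} yields
$\av{\eta^2\kappa}\leq6\av{\varphi[\eta]^2}$. By \eqref{morrey} and
\eqref{diag}, $\int[\eta]^2K\,d\mu_k(z)\leq C_\eta(1+|x|)^{-n-2s}$. With
\eqref{growth}, we conclude that for every $r$
\begin{equation}\label{cacc}
\av{\chi_{B_r\times B_r}\kappa}\leq C_r\ep_k .
\end{equation}

Passing to a subsequence, $\omega_k\rightharpoonup\omega$ and
$g_k\mu_k\rightharpoonup g\mu_\infty$, where
$\int_{B_r}|g|^2d\mu_\infty\leq Cr^{n-1}(1+\log r)^2$. Moreover
$\varphi\mu_k=\ep_k\omega_k\to0$ and
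$g_{k,n}\mu_k=-\sqrt{\ep_k}\,\omega_k\to0$ locally. In particular
$g_n=0$.

Below, $\vartheta_\delta=\vartheta_\delta(|x-z|)\in[0,1]$ is continuous,
vanishes for $|x-z|\leq\delta/2$, and equals $1$ for $|x-z|\geq\delta$.
The tails of all integrals are uniformly small by \eqref{morrey} and
\eqref{growth}.

\textbf{Step 2: $\omega$ is concentrated on $\Pi$.} Let
$0\leq\eta\in C_c^\infty(\re^n\setminus\Pi)$, and divide \eqref{sum} by
$\ep_k$. Since $\varphi\mu_k\to0$ locally, \eqref{diag} gives
$$
\int[\eta]^2K\bar\varphi\,d\mu_k(z)\leq o(1)(1+|x|)^{-n-2s}
$$
uniformly in $x$. Hence
$\ep_k^{-1}\av{\varphi\bar\varphi[\eta]^2}\to0$. By \eqref{dphi},
\eqref{cacc}, and \eqref{diag},
$$
\ep_k^{-1}\bigl|\av{(1-\vartheta_\delta)[\eta^2][\varphi]}\bigr|
\leq C\delta^{1/2-s}.
$$
For $\delta<{\rm dist}({\rm supp}\,\eta,\Pi)$, the remaining part
satisfies
\begin{align*}
\ep_k^{-1}\av{\vartheta_\delta[\eta^2][\varphi]}
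&=2\iint\vartheta_\delta[\eta^2]K\,d\omega_k(x)\,d\mu_k(z)\\
&\longrightarrow2\iint\eta(x)^2K\,d\omega(x)\,d\mu_\infty(z).
\end{align*}
The left-hand side of \eqref{sum} is nonnegative. Letting $\delta\to0$,
we see that the last integral vanishes. Thus
$\omega(\re^n\setminus\Pi)=0$.

\textbf{Step 3: $g=0$.} Let $\eta\in C_c^\infty(\re^n)$. Use \eqref{C}
with $i<n$ and $j=n$, and divide by $\sqrt{\ep_k}$. We have
$|\nu_i\bar\nu_n-\nu_n\bar\nu_i|\leq\sqrt{2\kappa}$. So, by \eqref{cacc}
and \eqref{diag}, the part with factor $1-\vartheta_\delta$ is at most
$C\delta^{1/2-s}$. Since $\nu_{k,n}\mu_k\rightharpoonup\mu_\infty$, the
part with factor $\vartheta_\delta$ converges to
$$
2\theta^2\int_\Pi g_i(x)\int_\Pi\vartheta_\delta\,
\frac{\eta(x)-\eta(z)}{|x-z|^{(n-1)+(1+2s)}}\,dz\,dx .
$$
Letting $\delta\to0$, we find $(-\Delta)^{s+1/2}g_i=0$ in
$\Pi=\re^{n-1}$, in the sense of distributions. Such entire solutions
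are affine \cite{F}, and so $g_i$ is constant by its growth bound. Its
mean on $B_1\cap\Pi$ is zero. Hence $g=0$.

\textbf{Step 4: conclusion.} Cover $\Pi\cap B_2$ by a grid of cubes $Q$
of side $\delta$ centered on $\Pi$. Then
$\mu_k(Q)\to\theta\delta^{n-1}$. By Step 3, the $\mu_k$-mean $g_{k,Q}$
of $g_k$ on $Q$ tends to $0$. For large $k$,
\begin{align*}
\sum_Q\int_Q|g_k-g_{k,Q}|^2d\mu_k
&=\sum_Q\frac1{\ep_k\,\mu_k(Q)}\iint_{Q\times Q}\kappa\,d\mu_k\,d\mu_k\\
&\leq C\delta^{1+2s},
\end{align*}
by \eqref{cacc}, with $C$ independent of $\delta$. By Step 2, the
$\omega_k$-measure of the rest of $B_1$ tends to zero. Therefore
$1=\omega_k(B_1)\leq C\delta^{1+2s}+o(1)$, which is false for small
$\delta$.
\end{proof}

\section{Homogeneous limits in $\re^3$ and $\re^4$}

The main result of this section makes no assumption on the values of
$w$ or on the regularity of its level sets.

\begin{prop}\label{cone3}
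Let $0<s<1/2$. Let $w\in BV_{\rm loc}(\re^3)$ be bounded, homogeneous,
and nonconstant. If $w$ satisfies \eqref{A} and the first bound in
\eqref{morrey}, then $w$ is flat.
\end{prop}

We may write $|Dw|=r\,dr\otimes\sigma$, where $\sigma$ is the total
variation of $w$ on $S^2$ and $\nu$ is tangent to $S^2$. Set
$A=\sigma(S^2)$. We need the following calibration lemma. Its last term
vanishes when $\nu\equiv e$.

\begin{lem}\label{calib}
Let $F(t)=\sum_{j\geq0}F_j(1+t)^j$ on $[-1,1]$, with $F_j\geq0$ and
$\widehat F:=\frac1\pi\int_0^\pi F(\cos\beta)\,d\beta<\infty$. Let
$x\in S^2$, and let $e\perp x$ be a unit vector. Then
$$
\int F(x\cdot y)\,d\sigma(y)\leq2\widehat FA+\widehat F
\int\Bigl(\frac2{1-x\cdot y}-1\Bigr)(1-e\cdot\nu(y))\,d\sigma(y).
$$
\end{lem}

\begin{proof}
By monotone convergence we may assume that $F$ is a polynomial. Define
$\Lambda$ by
$\Lambda(\cos\beta)\sin\beta=\int_0^\beta(F(\cos\beta')-\widehat F)\,d\beta'$.
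Let $\Lambda_j$ correspond to $F=(1+t)^j$. From
$$
\frac d{d\beta}\bigl(\sin\beta\,(1+\cos\beta)^{j-1}\bigr)
=j(1+\cos\beta)^j-(2j-1)(1+\cos\beta)^{j-1}
$$
we get $\Lambda_0=0$ and $j\Lambda_j=(1+t)^{j-1}+(2j-1)\Lambda_{j-1}$.
Hence $\Lambda$ is a polynomial, nonnegative and nondecreasing on
$[-1,1]$. It satisfies
\begin{equation}\label{ode}
F(t)-\widehat F=t\Lambda(t)-(1-t^2)\Lambda'(t).
\end{equation}
In particular $\Lambda(-1)=\widehat F-F(-1)\leq\widehat F$. Moreover
$$
\Lambda(\cos\beta)\sin\beta
=\int_\beta^\pi(\widehat F-F(\cos\beta'))\,d\beta'\leq(\pi-\beta)\Lambda(-1),
$$
and $\pi-\beta\leq2\cot(\beta/2)$. Thus $\Lambda_*:=\Lambda-\Lambda(-1)$
satisfies
\begin{equation}\label{Lstar}
0\leq\Lambda_*(t)\leq\widehat F\Bigl(\frac2{1-t}-1\Bigr).
\end{equation}

Let $t=x\cdot y$, $e'=e\times x$, and
$Y(y)=y\times e'=te-(e\cdot y)x$. The vector field
$$
\Xi(y)=y\times\nabla\bigl(\Lambda_*(x\cdot y)\,e'\cdot y\bigr)
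=\Lambda_*(t)Y+\Lambda'(t)(e'\cdot y)\,y\times x
$$
is tangent to $S^2$ and divergence free. Hence
$\int\Xi\cdot\nu\,d\sigma=0$. Let $h=\nu(y)-e$. Since $\nu(y)\perp y$
and $e\perp x$,
$$
Y\cdot\nu-t=(h\cdot x)(h\cdot y)-\tfrac t2|h|^2
\geq-\tfrac12|h|^2=-(1-e\cdot\nu).
$$
Here we used that the least eigenvalue of
$\frac12(x\otimes y+y\otimes x)$ is $(t-1)/2$. Also
$|(e'\cdot y)\,y\times x|\leq1-t^2$. By \eqref{ode},
$$
\Xi\cdot\nu\geq F(t)-\widehat F-t\Lambda(-1)-\Lambda_*(t)(1-e\cdot\nu).
$$
Integrate with respect to $\sigma$, and use
$t\Lambda(-1)\leq\widehat F$ and \eqref{Lstar}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cone3}]
Set $\gamma=1/2-s\in(0,1/2)$, $J(\tau,t)=(2\cosh\tau-2t)^{-3/2-s}$, and
$$
k(t)=\int_\re\cosh(\gamma\tau)J(\tau,t)\,d\tau,\qquad
F(t)=\int_\re(\cosh(\gamma\tau)-1)J(\tau,t)\,d\tau .
$$

\textbf{Step 1: reduction to the sphere.} In \eqref{A} take
$\eta=|x|^{-\gamma}\psi(L^{-1}\log|x|)$, with $\psi\in C_c^\infty(\re)$
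and $\int\psi^2=1$. At the pair of points $(e^\xi x,e^{\xi+\tau}y)$,
with $x,y\in S^2$,
$$
K\,d\mu\,d\mu=e^{2\gamma\xi+\gamma\tau}J(\tau,x\cdot y)\,
d\xi\,d\tau\,d\sigma(x)\,d\sigma(y).
$$
Also,
$$
\frac1L\int e^{2\gamma\xi+\gamma\tau}[\eta]^2d\xi
=2(\cosh(\gamma\tau)-1)+\|\psi-\psi(\cdot+\tau/L)\|_2^2 .
$$
The last term is at most $C\tau^2/L^2$. Both $F(x\cdot y)$ and
$\int\tau^2J\,d\tau$ are bounded by $C|x-y|^{-2s}$. This function is
integrable for $\sigma\otimes\sigma$, since $\sigma(B_r(x))\leq Cr$.
Letting $L\to\infty$,
\begin{equation}\label{sphere}
\iint k(x\cdot y)\,\varphi\kappa\,d\sigma\,d\sigma\leq
\iint F(x\cdot y)\,\varphi\bar\varphi\,d\sigma\,d\sigma<\infty .
\end{equation}

\textbf{Step 2: the kernels.} Let $\rho^2=2-2t$. The substitution
$2\sinh(\tau/2)=\rho r$ gives
$$
\rho^{2+2s}k(t)=\int_\re\frac{\cosh(\gamma\tau)}{\cosh(\tau/2)}\,
\frac{dr}{(1+r^2)^{3/2+s}} .
$$
The right-hand side decreases with $\rho\in(0,2]$. Hence
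\begin{equation}\label{klow}
k(t)\geq\frac{2\,k(-1)}{1-t},\qquad
k(-1)=\int_0^\infty\frac{r\,dr}{(1+r)^{3+2s}}=\frac1{(2-2\gamma)(3-2\gamma)}.
\end{equation}
Expanding $J$ in powers of $1+t$ shows that $F$ has the form required in
Lemma \ref{calib}. In polar coordinates in the plane,
$$
2\pi\widehat F={\rm p.v.}\int_{\re^2}\frac{1-|z|^{-\gamma}}{|e_1-z|^{3+2s}}\,dz
=\frac{\pi\,\Gamma(\gamma)\,\Gamma(1-\gamma/2)^2}
{(1-\gamma)\,\Gamma(2-\gamma)\,\Gamma(\gamma/2)^2}.
$$
This is the sharp Hardy constant for $(-\Delta)^{1-\gamma}$ in $\re^2$
(see \cite{FLS}), divided by $c_{2,1-\gamma}$. Therefore
$$
q:=\frac{2\widehat F}{k(-1)}=\frac{\gamma(3-2\gamma)}2\cdot
\frac{\Gamma(1+\gamma)\,\Gamma(1-\gamma/2)^2}{\Gamma(2-\gamma)\,\Gamma(1+\gamma/2)^2}.
$$
Both factors increase on $(0,1/2)$. For the second one, take the
logarithmic derivative and use that $\Gamma'/\Gamma$ is increasing. Thus
$$
q\leq\frac{\Gamma(3/4)^2}{2\,\Gamma(5/4)^2}=0.91\ldots<1 .
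$$

\textbf{Step 3: conclusion.} Choose $b=A^{-1}\int\nu\,d\sigma$. Then
$0\leq\varphi\leq2$ and $A\varphi(x)=\int\kappa\,d\sigma(y)$. Apply
Lemma \ref{calib} with $e=\nu(x)$, multiply by $\varphi(x)$, and use
\eqref{klow}. For $\sigma$-a.e.\ $x$,
$$
\varphi(x)\int F\,d\sigma(y)\leq
2\widehat F\int\frac{2\kappa}{1-x\cdot y}\,d\sigma(y)
\leq q\int k\kappa\,d\sigma(y).
$$
It follows that
$$
\iint F\varphi\bar\varphi\leq\iint F\varphi^2\leq q\iint k\varphi\kappa .
$$
By \eqref{sphere}, $\iint k\varphi\kappa=0$. Since
$\int k\kappa\,d\sigma(y)\geq k(-1)A\varphi(x)$, we get $\varphi=0$,
that is, $\nu=b$ a.e. So $w$ is a nondecreasing function of $b\cdot x$.
Being homogeneous and nonconstant, it is flat.
\end{proof}

The following dichotomy is known for minimizing cones
\cite{FV,DSV}. Here it comes from \eqref{B}.

\begin{lem}\label{moncone}
Let $w$ be a nonconstant homogeneous blow-down of a monotone solution in
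$\re^n$. Then $w$ is flat or independent of $x_n$. If $n=4$, then $w$ is
flat.
\end{lem}

\begin{proof}
Use the last inequality of Lemma \ref{compact} c), with $\eta\geq0$
radial. Its right-hand side converges absolutely. The map
$(rx,r'y)\mapsto(r'x,ry)$, where $|x|=|y|=1$, preserves
$\mu\otimes\mu$, $K$, and $[\nu_n]$, and it changes the sign of
$[\eta]$. So the right-hand side vanishes, and $\nu_n\kappa=0$ a.e.
Hence either $\nu$ is constant and $w$ is flat, or $\nu_n=0$ a.e.

Assume $n=4$ and $w=w(x')$. In \eqref{A} take $b=(b',0)$ and
$\eta=\eta_0(x')\psi(x_4/L)$, with $\int\psi^2=1$, and divide by $L$.
Integrating $K$ in the last variable gives a multiple of
$|x'-z'|^{-3-2s}$. The contribution of the increments of $\psi$ has a
kernel bounded by
$$
C\min\{L^{-2}|x'-z'|^{-1-2s},\ |x'-z'|^{-3-2s}\}.
$$
It tends to zero as $L\to\infty$, because $|Dw(x')|(B_r)\leq Cr^2$ in
$\re^3$. Thus $w(x')$ satisfies \eqref{A} in $\re^3$, and Proposition
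\ref{cone3} applies.
\end{proof}

\section{Blow-downs of global minimizers}

We show here that, however many wells $G$ has, only two of them appear
in a blow-down.

\begin{prop}\label{two}
Let $u$ be a nonconstant bounded global minimizer, or a bounded monotone
solution with constant limits. Then every blow-down of $u$ has the form
$p+(q-p)\chi_E$, where $p<q$ and $E$ is a minimizing cone.
\end{prop}

Let $L(A,B)=\int_A\int_BK$. A set $E$ is a \emph{subsolution} if
$L(A,E\setminus A)\geq L(A,E^c)$ for all bounded $A\subset E$. We
understand closures and boundaries in the measure theoretic sense. We
use two results of \cite[Theorems 4.1 and 5.1]{CRS}. Let $E$ be a
subsolution and $x\in\partial E$. Then
\begin{equation}\label{dens}
|E\cap B_r(x)|\geq cr^n\quad\text{for all }r>0 .
\end{equation}
If, in addition, $E^c$ contains a ball with $x$ on its boundary, then
\begin{equation}\label{visc}
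\limsup_{\ep\to0}\int_{|z-x|>\ep}(1-2\chi_E(z))K(x-z)\,dz\leq0 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{two}]
In both cases $u$ minimizes $\mathcal E$ among competitors with values
in $[\inf u,\sup u]$, and $\ell_u=c_u$ by Lemma \ref{levels}. Let
$$
\mathcal W=\{t\in[\inf u,\sup u]:G(t)=c_u\}.
$$
Let $\mathcal F$ be the set of $L^1_{\rm loc}$ limits of
$u_k=u(x_k+R_k\,\cdot)$, with $x_k\in\re^n$ and $R_k\to\infty$. This set
is closed under translations, dilations, and $L^1_{\rm loc}$ limits.

\textbf{Step 1: properties of $\mathcal F$.} Let $w\in\mathcal F$. By
\eqref{ell}, $w$ takes values in $\mathcal W$. Moreover, $w$ minimizes
the double integral in $\mathcal E(\cdot,B)$ among $\mathcal W$-valued
functions $\widetilde w$ that agree with $w$ outside a ball $B$. Indeed,
compare $u_k$ with $\widetilde w\chi_B+u_k\chi_{B^c}$, whose potential
energy in $B$ is minimal. Then pass to the limit, using Fatou's lemma
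and the fact that $L(B,B^c)<\infty$.

The scale invariant bound \eqref{radial} holds for $w$ at every center.
So, by Lemma \ref{compact} b), every limit of $w(x_0+r\,\cdot)$ as
$r\to0$ is a homogeneous element of $\mathcal F$. If $w$ is homogeneous,
such a limit is invariant in the direction $x_0$, and under all
translations that preserve $w$.

\textbf{Step 2: the extreme values are isolated.} Let $w\in\mathcal F$
be homogeneous and nonconstant, with essential infimum $p$ and essential
supremum $q$. Let $t<q$ belong to the essential range of $w$, and set
$h=(w-t)_+$ and $l=(t-w)_+$. Then
$$
[w]^2=[l]^2+[h]^2+2(h\bar l+\bar hl).
$$
Compare $w$ with the function obtained by replacing $w$ with
$\min(w,t)$ in $B_1$. This gives
$$
\int_{B_1}\int_{\re^n}h\bar l\,K\leq\int_{B_1}\int_{B_1^c}h\bar h\,K
\leq C(q-t)\int_{B_1}\frac{h\,dx}{(1-|x|)^{2s}}\leq C(q-t)\int_{B_1}h .
$$
In the last inequality we used homogeneity and $2s<1$. The left-hand
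side is at least $c\int_{B_1}h\int_{B_1}l$. Hence
$q-t\geq c\int_{B_1}(t-w)_+$, and $t$ cannot be arbitrarily close to
$q$. Thus $q$ is isolated in the essential range, and so is $p$. In
particular $E_+=\{w=q\}$ and $E_-=\{w=p\}$ have positive measure.

\textbf{Step 3: there is no well in $(p,q)$.} Suppose that
$\mathcal W\cap(p,q)\neq\emptyset$. Among the homogeneous elements of
$\mathcal F$ with extreme values $p$ and $q$, choose $w$ whose space $S$
of translation invariances has maximal dimension. Let
$d=n-\dim S\geq1$.

By Step 2, there is $t\in\mathcal W\cap(p,q)$ such that $w\leq t$
outside $E_+$. Replace $q$ by $t$ on a bounded set $A\subset E_+$. Since
$(t-w)^2-(q-w)^2=(q-t)(2w-t-q)$, minimality gives
\begin{equation}\label{sub}
L(A,E_+\setminus A)\geq L(A,E_+^c)+\frac{2(t-p)}{q-t}L(A,E_-).
\end{equation}
So $E_+$ is a subsolution. In the same way, $E_-$ is a subsolution.

Assume $d=1$, so that $E_\pm=\{\pm x_n>0\}$ after a rotation. Take
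$A=\{|x'|<1,\ 0<x_n<\delta\}$. By reflection,
$L(A,\{x_n>\delta\})=L(A,E_-)\geq c\delta^{1-2s}$. The interaction of
$A$ with the rest of the slab $\{0<x_n<\delta\}$ is
$o(\delta^{1-2s})$. This contradicts \eqref{sub} for small $\delta$.

Assume $d\geq2$. We adapt Frankel's argument \cite{Fr} for minimal
hypersurfaces in spheres. If the closures of $E_+$ and $E_-$ met at a
point $x_0\notin S$, then by \eqref{dens} any blow-up of $w$ at $x_0$
would take both values $p$ and $q$. By Step 1, this would contradict the
maximality of $S$. Hence the traces of the two closures on the unit
sphere $\Sigma$ of $S^\perp$ are at a geodesic distance
$\delta\in(0,\pi)$. Since $\Sigma$ is connected, they leave uncovered a
nonempty open subset of $\Sigma$.

Let $x\in\overline{E_+}\cap\Sigma$ and $y\in\overline{E_-}\cap\Sigma$
realize this distance. The spherical caps of radius $\delta$ centered at
$y$ and at $x$ provide exterior balls for $E_+$ at $x$ and for $E_-$ at
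$y$. So \eqref{visc} holds at both points. Let $O$ be the rotation of
the plane spanned by $x$ and $y$ with $Ox=y$, extended by the identity.
It moves each point of $\Sigma$ by at most $\delta$. Hence
$OE_+\cap E_-$ is a null set, because level sets of a distance function
are null. Adding the two inequalities \eqref{visc},
$$
\limsup_{\ep\to0}\int_{|z-y|>\ep}(1-\chi_{OE_+}-\chi_{E_-})K(y-z)\,dz\leq0 .
$$
The integrand is nonnegative. It is positive on a set of positive
measure, since the measures of $E_+\cap\Sigma$ and $E_-\cap\Sigma$ add
up to less than that of $\Sigma$. This is a contradiction.

\textbf{Step 4: conclusion.} By Proposition \ref{homog}, a blow-down of
$u$ is a nonconstant homogeneous element of $\mathcal F$. By Step 3, it
takes only two values $p<q$. By Step 1, applied to competitors with
values in $\{p,q\}$, the set where it equals $q$ is a minimizing cone.
\end{proof}

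\section{1-D symmetry}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u$ be a nonconstant bounded global minimizer in $\re^n$. By
Proposition \ref{two} and the hypothesis on cones, all its blow-downs
are flat. By Theorem \ref{flat}, $u$ is 1-D.

Let $u$ be a bounded monotone solution with constant limits in
$\re^{n+1}$. By Proposition \ref{two}, each blow-down corresponds to a
minimizing cone $E\subset\re^{n+1}$. By Lemma \ref{moncone}, either $E$
is a half-space or $E=E'\times\re$. In the second case $E'$ is a
minimizing cone in $\re^n$ \cite[Theorem 10.1]{CRS}, and hence a
half-space. Again Theorem \ref{flat} applies.

The last assertion follows from \cite{CV}.
\end{proof}

\begin{prop}\label{last}
Let $0<s<1/2$, and let $u$ be a bounded stable solution with
$\ell_u=c_u$. If $n=3$, or if $n=4$ and $u$ is monotone, then $u$ is
constant or $u=g(e\cdot x)$ with $g'>0$.
\end{prop}

\begin{proof}
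Assume that $u$ is not constant. By Proposition \ref{homog}, its
blow-downs are homogeneous and nonconstant. They are flat, by Lemma
\ref{compact} c) and Proposition \ref{cone3} if $n=3$, and by Lemma
\ref{moncone} if $n=4$. Now apply Theorem \ref{flat}.
\end{proof}

Recall that the profiles $\underline u$ and $\overline u$ of a monotone
solution in $\re^n$ are bounded stable solutions in $\re^{n-1}$. This
follows by passing to the limit in the stability inequality, with test
functions $\xi(x')\psi(x_n/L)$ and $L\to\infty$.

\begin{proof}[Proof of Theorem \ref{low}]
By Proposition \ref{last}, it suffices to check that $\ell_u=c_u$. For
global minimizers, and for monotone solutions with constant limits, this
is contained in Lemma \ref{levels}. The profiles of a monotone solution
in $\re^3$ are stable solutions in $\re^2$. By \cite[Theorem 2.12]{CS2},
they are constant or 1-D and strictly monotone. So Lemma \ref{levels} b)
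applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
Let $u$ be a nonconstant bounded stable solution in $\re^3$. Since
$3<10s$, Proposition \ref{homog} shows that its blow-downs are
homogeneous and nonconstant. By Lemma \ref{compact} c) and Proposition
\ref{cone3}, they are flat. By Theorem \ref{flat}, $u=g(e\cdot x)$ with
$g'>0$.

Finally, let $u$ be a bounded monotone solution in $\re^4$. By what we
have just proved, its profiles satisfy the hypothesis of Lemma
\ref{levels} b). Hence $\ell_u=c_u$, and $u$ is 1-D by Proposition
\ref{last}.
\end{proof}

\end{document}
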